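\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\renewcommand{\thesubsection}{\arabic{subsection}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{constr}[thm]{Construction}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\ocal}{\mathcal{O}}
\newcommand{\ccal}{\mathcal{C}}
\newcommand{\mcal}{\mathcal{M}}
\newcommand{\ncal}{\mathcal{N}}
\newcommand{\xcal}{\mathcal{X}}
\newcommand{\ycal}{\mathcal{Y}}
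\newcommand{\hh}{\mathfrak{h}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\Chow}{\mathrm{Chow}}
\newcommand{\DM}{\mathrm{DM}_{\mathrm{gm}}}

\title{Determinant classes and the effective Hodge conjecture.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The determinant of the second cohomology group of a surface is a Hodge class on a power of this surface. For a very general surface of large degree $d$ in $\PP^3$, we prove that the intersection number of this class with any algebraic cycle is divisible by all the primes between $d^3$ and $\exp(cd^{1/3})$. As an application, we show that a subvariety which is not orthogonal to this class has degree at least $\exp(\exp(c'd^{1/3}))$. Thus the Hodge conjecture cannot hold with polynomial, or even quasi-polynomial, bounds on the degrees of the subvarieties or on the denominators.
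\end{abstract}
\tableofcontents

\subsection{Introduction.}
Let $Y\subset\PP^s$ be a smooth complex projective variety and let $\alpha$ be an integral Hodge class on $Y$. The Hodge conjecture predicts a relation
\[m\alpha=\sum_i m_i[V_i]\]
in which the $V_i$ are subvarieties, and $m\geqslant 1$ and the $m_i$ are integers. Call \emph{size} of $(Y,\alpha)$ the maximum of $s$, the degree of $Y$, the sum of its Betti numbers and the Hodge norm of $\alpha$. By the theorem of Cattani, Deligne and Kaplan \cite{CDK95}, the pairs of size at most $K$ form finitely many algebraic families. The Hodge conjecture therefore implies that the denominator $m$ and the degrees of the $V_i$ can be bounded by a function of $K$. The \emph{effective} form of the conjecture asks how fast this function has to grow. It governs the cost of any direct search for cycles, such as the one proposed by Simpson in \cite{Sim08}. In this note we show that the function cannot be a polynomial, and that it grows faster than $\exp((\log K)^\kappa)$ for every $\kappa$.

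It is well known that one cannot always take $m=1$. Kollár \cite{BCC92} showed by specialisation that denominators are needed on very general hypersurfaces of suitable degree in $\PP^4$, and his method was developed by Soulé and Voisin \cite{SV05} and by Totaro \cite{Tot13}. More recently Engel, de Gaay Fortman and Schreieder \cite{EGFS25} proved that they are needed on very general principally polarised abelian varieties of dimension at least four. The Hodge classes on these hypersurfaces and abelian varieties are proportional to powers of the polarisation, so that linear sections represent them with a denominator at most the degree. To our knowledge no superpolynomial lower bound for the degrees of the $V_i$ was known. We will use the following classes.

\begin{defi}
\label{alldef}
We write $v_1\wedge\dots\wedge v_q$ for the tensor $\sum_{\sigma\in\mathfrak{S}_q}\sgn(\sigma)\,v_{\sigma(1)}\otimes\dots\otimes v_{\sigma(q)}$.
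\begin{enumerate}
\item If $\Lambda$ is a free module with basis $v_1,\dots,v_q$, we set $\delta(\Lambda)=v_1\wedge\dots\wedge v_q\in\Lambda^{\otimes q}$. It is well defined up to a unit.
\item Let $X\subset\PP^3$ be a smooth surface of degree $d$, with second Betti number $b=d^3-4d^2+6d-2$. The \emph{determinant class} of $X$ is
\[\delta_X=\delta(\HH^2(X,\Z))\in \HH^{2b}(X^b,\Z).\]
\end{enumerate}
\end{defi}

The class $\delta_X$ spans a Hodge substructure of rank one, hence is an integral Hodge class. Determinant classes are a standard test for the Hodge conjecture (see \cite{CS14} and \cite{Voi16}). If $X$ is very general then, by the computation of the monodromy group \cite{Bea86} and invariant theory, the Hodge conjecture for all the powers of $X$ amounts to the existence of one subvariety $V\subset X^b$ of dimension $b$ with $V\cdot\delta_X\neq 0$. Our first result is a divisibility property of these intersection numbers.

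\begin{thm}[Theorem \ref{thmA}]
There is a constant $c>0$ with the following property. Let $X\subset\PP^3$ be a very general surface of degree $d\geqslant 4$ and let $\ell$ be a prime with $d^3<\ell\leqslant\exp(cd^{1/3})$. Then $\ell$ divides every integer $m$ such that $m\delta_X$ is algebraic, and it divides $V\cdot\delta_X$ for every subvariety $V\subset X^b$ of dimension $b$.
\end{thm}

Our second result follows by multiplying these primes together.

\begin{thm}[Theorem \ref{thmB}]
There is a constant $c'>0$ such that for $d$ large and $X$ very general of degree $d$, every subvariety $V\subset X^b$ of dimension $b$ with $V\cdot\delta_X\neq0$ has degree at least $\exp(\exp(c'd^{1/3}))$ in the Segre embedding.
\end{thm}

The size of $(X^b,\delta_X)$ is only $\exp(O(d^3\log d))$, and this gives the statement announced above (Corollary \ref{corC}). These results are unconditional. They do not decide whether a nonzero multiple of $\delta_X$ is algebraic, and they say nothing about varieties $Y$ of fixed dimension.

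The proof has two steps. We first construct for each $\ell$ a surface of degree $O((\log\ell)^3)$ on which a determinant class is not algebraic at $\ell$. The obstruction comes from a specialisation of cycles, as in Kollár's method, to a surface with two Wahl singularities. Such a degeneration does not change the rational homology, but it changes the integral lattice by the index of the singularity, a fact exploited by Hacking in \cite{Hac13}. This index can be exponentially large in the length of the resolution. We then degenerate surfaces in $\PP^3$ to a generic projection of this surface, and show that $\delta_X$ inherits all these obstructions at the same time. The idea of passing from smooth hypersurfaces to arbitrary varieties through motivic nearby cycles is due to Ayoub \cite{Ayo07b}, who used it for Schur finiteness.

\subsection{Wahl singularities on surfaces of small degree.}
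Let $0<a<n$ be coprime integers. The \emph{Wahl singularity} of type $(n,a)$ is the cyclic quotient singularity $\frac{1}{n^2}(1,na-1)$, and $n$ is its \emph{index}. It has a $\Q$-Gorenstein smoothing, whose Milnor fibre has the rational homology of a point (\cite[Example 5.9.1]{Wah81}). The exceptional locus of its minimal resolution is a chain of smooth rational curves with self-intersections $-k_1,\dots,-k_r$. These curves span a lattice with discriminant group $\Z/n^2$, and we call $r$ the \emph{length} of the singularity.

Recall from \cite[Proposition 3.11]{KSB88} that these chains are obtained from $[4]$, which has type $(2,1)$, by the two operations
\[[k_1,\dots,k_r]\mapsto[k_1+1,k_2,\dots,k_r,2],\qquad [k_1,\dots,k_r]\mapsto[2,k_1,\dots,k_{r-1},k_r+1].\]
In particular $\sum k_i=3r+1$. On the column vector $(a,n-a)$ the operations act through the matrices $u=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$ and $v=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$.

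\begin{lem}
\label{short}
For every odd prime $\ell$ there is a Wahl singularity whose index is divisible by $\ell$ and whose length $r$ satisfies $r\geqslant2$ and $r=O(\log\ell)$.
\end{lem}
\begin{proof}
By Selberg's theorem, the Cayley graphs of $G=\mathrm{SL}_2(\mathbb{F}_\ell)$ for the generators $u^{\pm1},v^{\pm1}$ are expanders (\cite[Theorem 4.4.2]{Lub94}). For $I\subset G$ and $g\in G$ we have $|Ig\setminus I|=|Ig^{-1}\setminus I|$. Thus there is $\epsilon>0$, independent of $\ell$, such that $|I\cup Iu\cup Iv|\geqslant(1+\epsilon)|I|$ whenever $|I|\leqslant|G|/2$. The positive words in $u,v$ of length $O(\log\ell)$ therefore cover more than half of $G$, and the products of two of them cover $G$. One of these products sends $(1,1)$ to $(1,-1)$ modulo $\ell$, and the corresponding singularity has index divisible by $\ell$. Its length is at least $2$ because $\ell\neq2$.
\end{proof}

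We now put a given Wahl singularity on a surface whose degree is polynomial in the length.

\begin{constr}
Let $[k_1,\dots,k_r]$ be a Wahl chain with $r\geqslant2$. Let $x,y$ be affine coordinates on $\PP^1\times\PP^1$. Blow up $r-1$ times in a row the point of the strict transform of $\{y=0\}$ which lies over $x=0$. The fibre over $x=0$ becomes a reduced chain $C_1,\dots,C_r$ with self-intersections $-1,-2,\dots,-2,-1$, and $y/x^{i-1}$ is a coordinate on $C_i$.

Next, blow up enough smooth points of this fibre to make $C_i^2=-k_i$ for all $i$. This takes $e=\sum k_i-2r+2=r+3$ points. We choose the $j$-th one on $C_{i_j}$ with coordinate $\lambda_j$, the $\lambda_j\in\C^\times$ being distinct. Denote by $\widetilde{Z}$ the resulting surface, and by $\widetilde{Z}\to Z_0$ the contraction of the chain. The function $x$ defines a morphism $f\colon Z_0\to\PP^1$.

The strict transform $\sigma_j$ of the curve $y=\lambda_jx^{i_j-1}$ is a section which meets the exceptional curve over the $j$-th point. It is thus disjoint from the chain, and we may see it as a Cartier divisor on $Z_0$. We set
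\[A_0=\ocal_{Z_0}(\sigma_1+\dots+\sigma_e),\qquad A=A_0\otimes f^*\ocal(2).\]
\end{constr}

\begin{lem}
\label{veryample}
The line bundle $A$ is very ample, $\HH^1(Z_0,A)=0$ and $A^2\leqslant2e^3$.
\end{lem}
\begin{proof}
The fibre $f^{-1}(0)$ is a generically reduced Cartier divisor on a normal surface, hence is reduced. It has arithmetic genus zero, and its $e$ components pass through the singular point. It is therefore isomorphic to the union of $e$ concurrent lines spanning $\PP^e$, and $A_0$ restricts to $\ocal(1)$ on it. The other fibres are smooth rational curves on which $A_0$ has degree $e$. Thus $R^1f_*A_0=0$ and $Z_0$ embeds in $\PP(f_*A_0)$.

The curve $y=\lambda_jx^{i_j-1}$ has self-intersection $2(i_j-1)$ and is blown up $i_j$ times, so that $\sigma_j^2=i_j-2\geqslant-1$. Adding the $\sigma_j$ one at a time, we see that $f_*A_0$ is an iterated extension of $\ocal$ and of line bundles of degrees $\sigma_j\cdot(\sigma_1+\dots+\sigma_j)\geqslant-1$. Hence $\HH^1(\PP^1,f_*A_0)=0$, and $f_*A$ is a sum of line bundles of positive degrees. This gives the first two claims. Finally $\sigma_j\cdot\sigma_k\leqslant2r-2$ for all $j$ and $k$, so that $A^2\leqslant(2r-2)e^2+4e\leqslant2e^3$.
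\end{proof}

\begin{prop}
\label{smoothing}
There is a flat family of surfaces $Z_t\subset\PP^s$ of degree at most $2(r+3)^3$ over a smooth pointed curve, with special fibre $Z_0$, which induces a $\Q$-Gorenstein smoothing of the singular point. For $t\neq0$ the surface $Z_t$ is smooth and $\HH^1(Z_t,\ocal)=\HH^2(Z_t,\ocal)=0$.
\end{prop}
\begin{proof}
The group $\HH^2(Z_0,T_{Z_0})$ is dual to $\mathrm{Hom}(T_{Z_0},\omega_{Z_0})$. It vanishes, because on a general fibre of $f$ the first sheaf is globally generated and the second has degree $-2$. Thus there is no local-to-global obstruction to deformations (\cite[Proposition 6.4]{Wah81}, see also \cite[Section 3]{HP10}). The surface $Z_0$ is rational with a rational singularity, so that $\HH^1(Z_0,\ocal)=\HH^2(Z_0,\ocal)=0$. In particular $A$ lifts to every deformation, and we obtain a projective $\Q$-Gorenstein smoothing over a curve to which $A$ extends. After shrinking the curve, the remaining claims follow from Lemma \ref{veryample} and semicontinuity.
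\end{proof}

\subsection{A determinant which is not algebraic at a given prime.}
In this section we turn the index of a Wahl singularity into an obstruction on a double cover of $Z_t$.

\begin{nota}
We fix an odd prime $\ell$ and set $R=\Z_{(\ell)}$. For $Y$ smooth and projective we denote by $\HH^i(Y)$ the quotient of $\HH^i(Y,R)$ by its torsion, and we identify cohomology with homology by Poincaré duality. A class is \emph{$R$-algebraic} if it lies in the $R$-span of the classes of subvarieties. If $S$ is a surface with an involution $\iota$, we write $\HH^2(S)=\HH^+(S)\oplus\HH^-(S)$ for the decomposition into eigenspaces. It is orthogonal, so that both summands are unimodular.
\end{nota}

\begin{defi}
A connected smooth projective surface $S$ with an involution is \emph{admissible} if $b_1(S)=0$, all the elements of $\HH^+(S)$ are Hodge classes, and $\HH^-(S)$ contains no nonzero Hodge class.
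\end{defi}

\begin{constr}
Take the singularity given by Lemma \ref{short}, of index $n$, and the family of Proposition \ref{smoothing}. Let $g$ be a very general form of degree $6$ on $\PP^s$. We denote by $S_t\subset\PP(1,\dots,1,3)$ the double cover $w^2=g$ of $Z_t$, and by $\iota$ the covering involution. For $t\neq0$ small, $S_t$ is smooth and $\ocal(3)$ embeds it as a surface of degree $18A^2=O((\log\ell)^3)$.

The surface $S_0$ has two Wahl singularities, which are exchanged by $\iota$. Let $\widetilde{S}\to S_0$ be its minimal resolution. We denote by $Q\subset\HH^-(\widetilde{S})$ the anti-invariant part of the span of the exceptional curves, and by $T\subset\HH^-(\widetilde{S})$ its orthogonal complement. Thus $T$ is saturated and $T_\Q\simeq\HH^2(S_0,\Q)^-$.
\end{constr}

\begin{lem}
\label{NL}
The Hodge structure $T$ is nonzero and contains no nonzero Hodge class.
\end{lem}
\begin{proof}
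This is the usual monodromy proof of the Noether--Lefschetz theorem. Let $W\subset\PP(1,\dots,1,3)$ be the cone over $Z_0$, embedded by $\ocal(6)$. A general hyperplane section of $W$ has an equation $(w-\lambda)^2=g$ with $\lambda$ a cubic form, hence is a double cover of $Z_0$ as above. It is a rational homology manifold. The groups $\HH^2(-,\Q)$ of these surfaces form a local system $\mathcal{H}=\mathcal{H}^+\oplus\mathcal{H}^-$ on an open subset of the dual projective space. Up to a shift, it is the restriction of the Radon transform of the intersection complex of $W$.

The Radon transform is an equivalence on perverse sheaves modulo the constant ones (\cite[Théorème 5.5]{Bry86}). Therefore $\mathcal{H}$ has at most one non-constant simple constituent. The loop $w^2=e^{i\theta}g$ acts on $\mathcal{H}^-$ by $-1$, so that $\mathcal{H}^-$ has no constant constituent. It is thus simple or zero.

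The $(2,0)$-part of $T$ is $\HH^0(\widetilde{Z},\omega_{\widetilde{Z}}\otimes A^{\otimes3})$. It is nonzero, as it contains the pullback of a generator of $\omega_{\PP^2}(3)$ under a finite linear projection $Z_0\to\PP^2$. The Hodge classes in a very general fibre of $\mathcal{H}^-$ are stable under monodromy and form a proper subspace, hence they vanish.
\end{proof}

\begin{lem}
\label{disc}
The discriminant group $T^\vee/T$ is isomorphic to $R/n^2R$.
\end{lem}
\begin{proof}
Let $S^\circ$ be the smooth locus of $S_0$. It contains the ample curve $D=\{w=0\}$. A connected finite étale cover of $S^\circ$ extends to a normal surface finite over $S_0$, on which the preimage of $D$ is ample, hence connected. It follows that $\HH_1(D,\Z)\to\HH_1(S^\circ,\Z)$ is surjective. As $\iota$ fixes $D$ pointwise, we get $\HH_1(S^\circ,R)^-=0$. The exact sequence
\[\HH^2(\widetilde{S},R)\to\HH^2(\widetilde{S}\setminus S^\circ,R)\to\HH^3_c(S^\circ,R)\simeq\HH_1(S^\circ,R)\]
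then shows that $\HH^-(\widetilde{S})\to Q^\vee$ is surjective. Thus $Q$ and $T$ are the orthogonal complements of each other in a unimodular lattice, and $T^\vee/T\simeq Q^\vee/Q$. Finally $Q$ is the lattice of the Wahl chain with its form multiplied by the unit $2$.
\end{proof}

For $t\neq0$ in a small disc, the specialisation map $S_t\to S_0$ collapses two rational homology balls. It induces an isomorphism on rational homology which preserves the intersection form. We use it to identify $\HH^-(S_t)_\Q$ with $T_\Q$.

\begin{lem}
\label{specialise}
Let $t$ be very general in this disc. For all $k\geqslant 1$ and every $R$-algebraic class $\alpha\in\HH^-(S_t)^{\otimes k}$, there is a Hodge class $\gamma\in\HH^-(\widetilde{S})^{\otimes k}$ whose orthogonal projection to $T_\Q^{\otimes k}$ is $\alpha$.
\end{lem}
\begin{proof}
The relative Hilbert schemes of the powers of our family have countably many components, which are proper over the base. As $t$ is very general, every subvariety of $S_t^k$ is a member of a flat family over a finite cover of the disc. Taking the limit at $0$, we see that the image of $\alpha$ in $\HH_{2k}(S_0^k,\Q)$ is the class of a cycle with coefficients in $R$.

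Each subvariety of $S_0^k$ is the birational image of a subvariety of $\widetilde{S}^k$. Indeed each of its $k$ projections either is constant or sends the generic point to $S^\circ$. Our cycle is therefore the pushforward of a cycle on $\widetilde{S}^k$ with coefficients in $R$. We take for $\gamma$ the component of its class in the direct summand $\HH^-(\widetilde{S})^{\otimes k}$. The pushforward to $S_0$ kills $Q$, which gives the result.
\end{proof}

We can now prove the main result of the section.

\begin{prop}
\label{obstruction}
For every odd prime $\ell$ there is an admissible surface $S$ of degree $O((\log\ell)^3)$ in some projective space with the following property. If the rank $q$ of $\HH^-(S)$ is smaller than $\ell$, then $\delta(\HH^-(S))\in\HH^{2q}(S^q)$ is not $R$-algebraic.
\end{prop}
\begin{proof}
Take $S=S_t$ with $t$ as in Lemma \ref{specialise}. We have $\HH^1(S,\ocal)=\HH^1(Z_t,\ocal\oplus\ocal(-3))=0$ by Kodaira vanishing, and $\HH^+(S)_\Q=\HH^2(Z_t,\Q)$ is of type $(1,1)$. A Hodge class in $\HH^-(S)$ is $R$-algebraic by the Lefschetz theorem, hence vanishes by Lemma \ref{specialise} with $k=1$ and Lemma \ref{NL}. Thus $S$ is admissible.

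As $\ell$ is odd, $T$ has an orthogonal basis $\tau_1,\dots,\tau_q$. By Lemma \ref{disc} we can assume that $\tau_i^2\in R^\times$ for $i<q$ and that $\tau_q^2\in n^2R^\times$. The lattice $\HH^-(S)\subset T_\Q$ is unimodular, so that comparing discriminants gives
\[\delta(\HH^-(S))=\frac{\eta}{n}\,\tau_1\wedge\dots\wedge\tau_q\qquad\text{with }\eta\in R^\times.\]
Assume that this class is $R$-algebraic, and let $\gamma$ be given by Lemma \ref{specialise}. Because $q!\in R^\times$ we may replace $\gamma$ by its alternating part. Write $\gamma=\sum_j\gamma_j$ according to the decomposition of Hodge structures
\[\textstyle\bigwedge^q\HH^-(\widetilde{S})_\Q=\bigoplus_j\bigwedge^{q-j}T_\Q\otimes\bigwedge^jQ_\Q.\]
We have $\gamma_0=\delta(\HH^-(S))$. The Hodge structure $\bigwedge^{q-1}T_\Q$ is a Tate twist of $T_\Q$, and $Q$ is spanned by Hodge classes. Hence $\gamma_1=0$ by Lemma \ref{NL}.

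Now pair the first $q-1$ factors of $\gamma$ with $\tau_1,\dots,\tau_{q-1}$. The result lies in $\HH^-(\widetilde{S})$. The $\gamma_j$ with $j\geqslant2$ do not contribute, because each of their terms has a vector of $Q$ among its first $q-1$ factors. Therefore
\[\frac{\eta}{n}\,\tau_1^2\cdots\tau_{q-1}^2\cdot\tau_q\in\HH^-(\widetilde{S}).\]
As $T$ is saturated and $\ell$ divides $n$, this is a contradiction.
\end{proof}

\subsection{From surfaces in projective space to admissible surfaces.}
In this section we prove the following comparison. We keep the notation $R=\Z_{(\ell)}$, and we denote by $N=b+2\leqslant d^3$ the sum of the Betti numbers of a smooth surface of degree $d\geqslant4$ in $\PP^3$.

\begin{prop}
\label{transfer}
Assume that $\ell>d^3$ and that $\delta_X$ is $R$-algebraic for every smooth surface $X\subset\PP^3$ of degree $d$. Let $S$ be an admissible surface of degree at most $d$. Then $\HH^-(S)$ has rank $q\leqslant N$, and $\delta(\HH^-(S))$ is $R$-algebraic.
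\end{prop}

We begin with the degeneration. Below, $(B,0)$ is a smooth pointed curve that we shrink freely around $0$, and $B^*=B\setminus\{0\}$. For a $B$-scheme $\xcal$ we denote by $\xcal^*$ its restriction to $B^*$.

\begin{lem}
\label{model}
Under the hypotheses of Proposition \ref{transfer}, there is a smooth threefold $\xcal$, projective over some $B$, such that:
\begin{enumerate}
\item $\xcal^*\to B^*$ is a family of smooth surfaces $X_t\subset\PP^3$ of degree $d$, and its $b$-th fibre power carries a cycle $\Gamma_0$ with coefficients in $R$ whose class on each fibre is $\pm\delta_{X_t}$.
\item The fibre $\xcal_0$ is a reduced divisor with simple normal crossings. One of its components $D_0$ is birational to $S$, and the others are birationally ruled.
\end{enumerate}
\end{lem}
\begin{proof}
A generic projection of $S$ to $\PP^3$ is birational onto a surface with ordinary singularities (\cite[Chapter 4, Section 6]{GH78}). Adding general planes, we obtain a surface $F=0$ of degree $d$ with ordinary singularities. Let $G$ be a general form of degree $d$. By the countability of Hilbert schemes, the cycle $\Gamma_0$ exists on the pullback $\ycal\to B$ of the pencil $F+tG=0$ under a suitable base change sending $0$ to $t=0$. By semistable reduction \cite{KKMS73}, after a further base change there is a projective resolution $\xcal\to\ycal$, which is an isomorphism over $B^*$, such that $\xcal_0$ is reduced with simple normal crossings.

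It remains to see that the exceptional divisors are ruled. Write $t=z^k$ with $z$ a local parameter on $B$. The singularities of $\ycal$ are analytically of the form
\[x_1x_2=z^k,\qquad x_1x_2x_3=z^k,\qquad x_1x_2=x_3z^k,\qquad x_1^2-x_2^2x_3=z^k.\]
The first three are toric and Gorenstein. The last one is compound Du Val, as is seen on the section $x_3=z$. Thus they are all canonical, and the exceptional divisors over a canonical threefold are birationally ruled by \cite[Corollary 2.14]{Rei80}.
\end{proof}

The monodromy of this degeneration is infinite in general, and it is no longer enough to take the limit of $\Gamma_0$ in $\xcal_0^b$. We use nearby cycles instead. Denote by $\Chow(B^*,R)$ the category of Chow motives of smooth projective $B^*$-schemes and by $\DM(\C,R)$ the category of geometric Voevodsky motives. We write $\hh(Y)$ for the cohomological motive of $Y$ and $\LL$ for the Lefschetz motive, whose cohomology is in degree $2$.

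\begin{thm}[Ayoub]
\label{nearby}
There is an $R$-linear symmetric monoidal functor
\[\psi\colon\Chow(B^*,R)\to\DM(\C,R)\]
with $\psi(\LL)=\LL$, which has the following properties for $\xcal$ as in Lemma \ref{model}.
\begin{enumerate}
\item The rational Betti cohomology of $\psi(\hh(\xcal^*))$ is isomorphic to $\HH^*(X_t,\Q)$.
\item The motive $\psi(\hh(\xcal^*))$ is the direct image of a motive $\Psi$ on $\xcal_0$. The restriction of $\Psi$ to the smooth locus of $\xcal_0$ is the unit, and its restriction to any other open stratum is an iterated extension of shifts of Tate twists of the unit.
\end{enumerate}
\end{thm}

This is the nearby cycles functor of \cite[Section 3.5]{Ayo07a}, applied to modules over motivic cohomology with coefficients in $R$. Over $\C$ these modules are Voevodsky motives by \cite{RO08}. The functor is monoidal by \cite[Théorème 3.5.17]{Ayo07a}, and the first property is \cite[Théorème 4.9]{Ayo10}. For the second, nearby cycles commute with projective direct images, and the restriction of $\Psi$ to a component of $\xcal_0$ is the direct image of the unit from its open stratum (\cite[Section 3.3]{Ayo07a}, \cite[Theorem 6.1]{AIS17}). The description on the other strata follows by purity.

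We will also use Bondarko's weight complex functor $\DM(\C,R)\to\mathrm{K}^b(\Chow(\C,R))$. It is exact and is the identity on Chow motives \cite{Bon10}, and it is symmetric monoidal \cite{Aok20}. The associated spectral sequence, which converges to rational Betti cohomology, degenerates at $E_2$ for weight reasons.

\begin{constr}
Let $\mcal$ be the category of pure motives over $\C$ in which the correspondences from $Y$ to $Y'$ are the $R$-algebraic classes in $\HH^*(Y\times Y')$. Composing $\psi$ with the weight complex and with the functor $\Chow(\C,R)\to\mcal$, we get a symmetric monoidal functor
\[\overline{\psi}\colon\Chow(B^*,R)\to\mathrm{K}^b(\mcal).\]
For $\ccal\in\mathrm{K}^b(\mcal)$, we apply $\HH^*$ to each term, take the cohomology of the resulting complex and divide by the torsion. We denote the result by $\Phi(\ccal)$. It is a free $R$-module, graded by the position in the complex and by the degree in $\HH^*$, which we call the \emph{weight}. The total degree is the sum of the two. By the Künneth formula, in which the $\mathrm{Tor}$ terms are torsion, $\Phi$ is symmetric monoidal for the sign rule given by the total degree.
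\end{constr}

Let $\ncal\subset\mcal$ be the full subcategory generated under sums and summands by the $\hh(D)\otimes\LL^i$ with $\dim D\leqslant1$ and $i\in\Z$. It is stable under duality. The Künneth projectors of a curve are algebraic, so that each object of $\ncal$ is functorially a sum of objects of a single weight, and those of weight $2$ are sums of copies of $\LL$. Let $\hh^-\in\mcal$ be the summand of $\hh(S)$ cut out by $(1-\iota)/2$. Its cohomology is $\HH^-(S)$, which has no nonzero Hodge class. Hence there is no nonzero morphism between $\hh^-$ and an object of $\ncal$, in either direction.

\begin{lem}
\label{splitting}
The complex $\ccal=\overline{\psi}(\hh(\xcal^*))$ is isomorphic to $\hh^-\oplus\ccal'$, with $\hh^-$ in position $0$ and $\ccal'\in\mathrm{K}^b(\ncal)$.
\end{lem}
\begin{proof}
By localisation and Theorem \ref{nearby}, $\psi(\hh(\xcal^*))$ is an iterated extension of shifts and twists of the motives with compact support of the open strata. The motive with compact support of an open stratum is in turn an iterated extension of the motive of its closure and of shifts of motives of smaller closed strata. Taking cones, we represent $\ccal$ by a complex whose terms are sums of twists of motives of closed strata, in which $\hh(D_0)$ appears exactly once, untwisted and in position $0$.

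The complement of $\hh^-$ in $\hh(S)$ has unimodular cohomology spanned by algebraic classes, hence is a sum of powers of $\LL$ in $\mcal$. By the blow-up formula, $\hh(D_0)$ is then the sum of $\hh^-$ and of an object of $\ncal$. The other closed strata are points, curves and birationally ruled surfaces, so that their motives lie in $\ncal$. The components of the differential to and from $\hh^-$ vanish, finishing the proof.
\end{proof}

Poincaré duality on $\xcal^*$ gives a perfect pairing $\beta\colon\ccal\otimes\ccal\to\LL^2$, for which $\hh^-$ and $\ccal'$ are orthogonal. By the first part of Theorem \ref{nearby} and the degeneration of the weight spectral sequence, $\Lambda=\Phi(\ccal)$ has rank $N$ and lies in total degrees $0$, $2$ and $4$. In particular the sign rule plays no role on $\Lambda$, and
\[\Lambda=\HH^-(S)\oplus\Lambda',\qquad\Lambda'=\Phi(\ccal'),\]
is an orthogonal sum of unimodular lattices. This already shows that $q\leqslant N$.

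\begin{lem}
\label{complement}
There is a morphism $\varepsilon\colon\LL^{N-q}\to\ccal'^{\otimes(N-q)}$ in $\mathrm{K}^b(\mcal)$ such that $\Phi(\varepsilon)$ is a unit multiple of $\delta(\Lambda')$.
\end{lem}
\begin{proof}
Write $\ccal'=\ccal_{<2}\oplus\ccal_2\oplus\ccal_{>2}$ according to the weight. The pairing $\beta$ identifies $\ccal_{>2}$ with $\ccal_{<2}^\vee\otimes\LL^2$, so that there is a coevaluation $\theta\colon\LL^2\to\ccal_{<2}\otimes\ccal_{>2}$. We have $\Phi(\theta)=\sum_{i=1}^p u_i\otimes u_i^*$, where $(u_i)$ and $(u_i^*)$ are dual bases of $\Phi(\ccal_{<2})$ and $\Phi(\ccal_{>2})$.

The parts of $\Lambda$ of total degrees $0$ and $4$ come from the summands $\un$ and $\LL^2$ of $\hh(\xcal^*)$, which exist because $d\in R^\times$. They have weights $0$ and $4$. Thus $\Phi(\ccal_2)$ lies in total degree $2$, that is in position $0$. The terms of $\ccal_2$ are sums of copies of $\LL$, so that there are morphisms $v_1,\dots,v_k\colon\LL\to\ccal_2$ inducing a basis of $\Phi(\ccal_2)$. We have $2p+k=N-q$. Let $\varepsilon$ be the alternating sum of the permutations of $\theta^{\otimes p}\otimes v_1\otimes\dots\otimes v_k$. Then
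\[\Phi(\varepsilon)=p!\;u_1\wedge u_1^*\wedge\dots\wedge u_p\wedge u_p^*\wedge\Phi(v_1)\wedge\dots\wedge\Phi(v_k),\]
and $p!$ is a unit because $\ell>N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{transfer}]
Let $h$ be the hyperplane class on $\xcal^*$. On the $N$-th fibre power of $\xcal^*$, consider the cycle class
\[\Gamma=\frac{1}{b!}\sum_{\sigma\in\mathfrak{S}_N}\sgn(\sigma)\,\sigma_*\bigl(\Gamma_0\times1\times h^2/d\bigr).\]
It is alternating, and its cohomology class on a fibre is $\pm\delta(\HH^*(X_t,\Z))$. Its self-intersection on a fibre is therefore $\pm N!$. We see it as a morphism $\LL^N\to\hh(\xcal^*)^{\otimes N}$. The functors $\overline{\psi}$ and $\Phi$ are $R$-linear and symmetric monoidal, so that $\Phi(\overline{\psi}(\Gamma))\in\Lambda^{\otimes N}$ is again alternating with self-intersection $\pm N!$. As $\Lambda$ is unimodular of rank $N$, this tensor is a unit multiple of $\delta(\Lambda)$.

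Now use $\beta$ to pair the last $N-q$ factors of $\overline{\psi}(\Gamma)$ with the morphism $\varepsilon$ of Lemma \ref{complement}, and project the first $q$ factors to $\hh^-$. We obtain a morphism
\[\LL^q\to(\hh^-)^{\otimes q}\]
in $\mathrm{K}^b(\mcal)$, whose image under $\Phi$ is a unit multiple of $(N-q)!\,\mathrm{disc}(\Lambda')\,\delta(\HH^-(S))$, hence of $\delta(\HH^-(S))$. Its source and target are concentrated in position $0$. It is thus a morphism of $\mcal$, that is an $R$-algebraic class on $S^q$.
\end{proof}

\subsection{Denominators and degrees.}
Let $X\subset\PP^3$ be a smooth surface of degree $d\geqslant4$. The Künneth projector
\[\pi=[\Delta_X]-[\mathrm{pt}\times X]-[X\times\mathrm{pt}]\]
is equal to $\sum_iv_i\otimes v_i^*$, for dual bases $(v_i)$ and $(v_i^*)$ of $\HH^2(X,\Z)$. Denote by $p_{ij}\colon X^b\times X^b\to X\times X$ the projection to the $i$-th factor on the left and the $j$-th factor on the right. Then
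\begin{equation}
\label{square}
\delta_X\times\delta_X=\pm\sum_{\sigma\in\mathfrak{S}_b}\sgn(\sigma)\prod_{i=1}^bp_{i\sigma(i)}^*\pi.
\end{equation}

\begin{thm}
\label{thmA}
There is a constant $c>0$ with the following property. Let $X\subset\PP^3$ be a very general surface of degree $d\geqslant 4$ and let $\ell$ be a prime with $d^3<\ell\leqslant\exp(cd^{1/3})$. Then $\ell$ divides every integer $m$ such that $m\delta_X$ is algebraic, and it divides $V\cdot\delta_X$ for every subvariety $V\subset X^b$ of dimension $b$.
\end{thm}
\begin{proof}
We choose $c$ so that the surface $S$ of Proposition \ref{obstruction} has degree at most $d$ whenever $\ell\leqslant\exp(cd^{1/3})$. Assume that $m\delta_X$ is algebraic with $m$ prime to $\ell$. In the space of smooth surfaces of degree $d$, the locus where this multiple of the determinant class is algebraic is a countable union of closed subvarieties. As $X$ is very general, it is the whole space. By Proposition \ref{transfer} the rank of $\HH^-(S)$ is at most $N<\ell$ and $\delta(\HH^-(S))$ is $R$-algebraic. This contradicts Proposition \ref{obstruction}.

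By \eqref{square} the class $\delta_X\times\delta_X$ is algebraic. Applying it to $V$ as a correspondence shows that $(V\cdot\delta_X)\delta_X$ is algebraic, so that the second claim follows from the first.
\end{proof}

To pass to degrees we need a bound of Bézout type.

\begin{lem}
\label{bezout}
For every subvariety $V\subset X^b$ of dimension $b$ we have
\[(V\cdot\delta_X)^2\leqslant b!\,(8d^2)^b\,(\deg V)^2.\]
\end{lem}
\begin{proof}
We measure degrees on $X^b\times X^b$ with the sum of the $2b$ hyperplane classes. For a cycle class $\alpha$ with rational coefficients, let $\|\alpha\|$ be the infimum of $\deg\alpha_++\deg\alpha_-$ over all expressions $\alpha=\alpha_+-\alpha_-$ with $\alpha_\pm$ effective. Intersecting with a hyperplane class does not increase $\|\alpha\|$.

We claim that $\|p_{ij}^*[\Delta_X]\cdot W\|\leqslant d^2\deg W$ for every subvariety $W$ of dimension at least $2$. Let $h$ and $h'$ be the hyperplane classes of the two factors involved. If $p_{ij}(W)\subset\Delta_X$, the product is $c_2(X)\cdot W=(d^2-4d+6)h^2\cdot W$ and the claim is clear. Otherwise let $\mu\colon W'\to W$ be the blow-up of the preimage of $\Delta_X$, with exceptional divisor $E$. By \cite[Proposition 6.1 and Corollary 4.2.2]{Ful98} the product is $\mu_*((4-d)hE-E^2)$. The diagonal is cut out by bilinear forms, so that $D=h+h'-E$ is base point free. We have $E^2=(h+h')E-DE$. The three classes $hE$, $(h+h')E$ and $DE$ are effective, and their degrees are at most that of $(h+h')^2\cdot W$ because $h$, $h'$ and $D$ are nef. This gives the bound $(d-2)\deg W$ and proves the claim.

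In cohomology $\pi=[\Delta_X]-(h^2+h'^2)/d$, and intersecting with this cycle multiplies $\|\alpha\|$ by at most $2d^2$. As $\deg(V\times V)\leqslant4^b(\deg V)^2$, the lemma follows by intersecting \eqref{square} with $V\times V$.
\end{proof}

\begin{thm}
\label{thmB}
There is a constant $c'>0$ such that the following holds for $d$ large and $X\subset\PP^3$ very general of degree $d$. Every integer $m\geqslant1$ such that $m\delta_X$ is algebraic, and the degree of every subvariety $V\subset X^b$ of dimension $b$ with $V\cdot\delta_X\neq0$, are at least $\exp(\exp(c'd^{1/3}))$.
\end{thm}
\begin{proof}
Set $x=\exp(cd^{1/3})$. By the prime number theorem, for $d$ large the product of the primes $\ell$ with $d^3<\ell\leqslant x$ is at least $\exp(x/2)$. By Theorem \ref{thmA} this product divides $m$ and $V\cdot\delta_X$. The factor $b!\,(8d^2)^b$ of Lemma \ref{bezout} is $\exp(O(d^3\log d))$, so that any $c'<c$ works.
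\end{proof}

\begin{cor}
\label{corC}
For every $\kappa>0$ there are pairs $(Y,\alpha)$ of arbitrarily large size $K$, with $Y$ simply connected and $\HH^*(Y,\Z)$ torsion free, such that:
\begin{enumerate}
\item $\alpha$ is not a $\Q$-linear combination of classes of subvarieties of degree at most $\exp((\log K)^\kappa)$.
\item $m\alpha$ is not algebraic for $1\leqslant m\leqslant\exp((\log K)^\kappa)$.
\end{enumerate}
\end{cor}
\begin{proof}
Take $Y=X^b\subset\PP^{4^b-1}$ and $\alpha=\delta_X$. The degree of $Y$ is $(2b)!\,(d/2)^b$ and the sum of its Betti numbers is $N^b$. The Hodge metric and the intersection form define the same volume on $\HH^2(X,\mathbb{R})$, so that the Hodge norm of $\delta_X$ is $\sqrt{b!}$. Hence $\log K=O(d^3\log d)$. Because $\delta_X^2=\pm b!$ is nonzero, any expression of $\delta_X$ as a combination of subvarieties involves one with $V\cdot\delta_X\neq0$. Both claims now follow from Theorem \ref{thmB} for $d$ large.
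\end{proof}

\begin{thebibliography}{KKMS73}

\bibitem[AIS17]{AIS17}
Joseph Ayoub, Florian Ivorra, and Julien Sebag.
\newblock Motives of rigid analytic tubes and nearby motivic sheaves.
\newblock {\em Ann. Sci. \'Ec. Norm. Sup\'er. (4)}, 50, 2017.

\bibitem[Aok20]{Aok20}
Ko Aoki.
\newblock The weight complex functor is symmetric monoidal.
\newblock {\em Adv. Math.}, 368, 2020.

\bibitem[Ayo07a]{Ayo07a}
Joseph Ayoub.
\newblock Les six op\'erations de Grothendieck et le formalisme des cycles \'evanescents dans le monde motivique. II.
\newblock {\em Ast\'erisque}, 315, 2007.

\bibitem[Ayo07b]{Ayo07b}
Joseph Ayoub.
\newblock The motivic vanishing cycles and the conservation conjecture.
\newblock In {\em Algebraic cycles and motives. Vol. 1}, London Math. Soc. Lecture Note Ser. 343. Cambridge Univ. Press, 2007.

\bibitem[Ayo10]{Ayo10}
Joseph Ayoub.
\newblock Note sur les op\'erations de Grothendieck et la r\'ealisation de Betti.
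\newblock {\em J. Inst. Math. Jussieu}, 9, 2010.

\bibitem[BCC92]{BCC92}
Edoardo Ballico, Fabrizio Catanese, and Ciro Ciliberto, editors.
\newblock Trento examples.
\newblock In {\em Classification of irregular varieties}, Lecture Notes in Math. 1515. Springer, 1992.

\bibitem[Bea86]{Bea86}
Arnaud Beauville.
\newblock Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes.
\newblock In {\em Complex analysis and algebraic geometry}, Lecture Notes in Math. 1194. Springer, 1986.

\bibitem[Bon10]{Bon10}
Mikhail Bondarko.
\newblock Weight structures vs. $t$-structures; weight filtrations, spectral sequences, and complexes (for motives and in general).
\newblock {\em J. K-Theory}, 6, 2010.

\bibitem[Bry86]{Bry86}
Jean-Luc Brylinski.
\newblock Transformations canoniques, dualit\'e projective, th\'eorie de Lefschetz, transformations de Fourier et sommes trigonom\'etriques.
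\newblock {\em Ast\'erisque}, 140--141, 1986.

\bibitem[CDK95]{CDK95}
Eduardo Cattani, Pierre Deligne, and Aroldo Kaplan.
\newblock On the locus of Hodge classes.
\newblock {\em J. Amer. Math. Soc.}, 8, 1995.

\bibitem[CS14]{CS14}
Fran\c{c}ois Charles and Christian Schnell.
\newblock Notes on absolute Hodge classes.
\newblock In {\em Hodge theory}, Math. Notes 49. Princeton Univ. Press, 2014.

\bibitem[EGFS25]{EGFS25}
Philip Engel, Olivier de Gaay Fortman, and Stefan Schreieder.
\newblock Matroids and the integral Hodge conjecture for abelian varieties.
\newblock Preprint, 2025.

\bibitem[Ful98]{Ful98}
William Fulton.
\newblock {\em Intersection theory}.
\newblock Springer, second edition, 1998.

\bibitem[GH78]{GH78}
Phillip Griffiths and Joseph Harris.
\newblock {\em Principles of algebraic geometry}.
\newblock Wiley, 1978.

\bibitem[Hac13]{Hac13}
Paul Hacking.
\newblock Exceptional bundles associated to degenerations of surfaces.
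\newblock {\em Duke Math. J.}, 162, 2013.

\bibitem[HP10]{HP10}
Paul Hacking and Yuri Prokhorov.
\newblock Smoothable del Pezzo surfaces with quotient singularities.
\newblock {\em Compos. Math.}, 146, 2010.

\bibitem[KKMS73]{KKMS73}
George Kempf, Finn Knudsen, David Mumford, and Bernard Saint-Donat.
\newblock {\em Toroidal embeddings. I}.
\newblock Lecture Notes in Math. 339. Springer, 1973.

\bibitem[KSB88]{KSB88}
J\'anos Koll\'ar and Nicholas Shepherd-Barron.
\newblock Threefolds and deformations of surface singularities.
\newblock {\em Invent. Math.}, 91, 1988.

\bibitem[Lub94]{Lub94}
Alexander Lubotzky.
\newblock {\em Discrete groups, expanding graphs and invariant measures}.
\newblock Progr. Math. 125. Birkh\"auser, 1994.

\bibitem[Rei80]{Rei80}
Miles Reid.
\newblock Canonical $3$-folds.
\newblock In {\em Journ\'ees de g\'eom\'etrie alg\'ebrique d'Angers}. Sijthoff \& Noordhoff, 1980.

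\bibitem[R{\O}08]{RO08}
Oliver R\"ondigs and Paul Arne {\O}stv{\ae}r.
\newblock Modules over motivic cohomology.
\newblock {\em Adv. Math.}, 219, 2008.

\bibitem[Sim08]{Sim08}
Carlos Simpson.
\newblock Algebraic cycles from a computational point of view.
\newblock {\em Theoret. Comput. Sci.}, 392, 2008.

\bibitem[SV05]{SV05}
Christophe Soul\'e and Claire Voisin.
\newblock Torsion cohomology classes and algebraic cycles on complex projective manifolds.
\newblock {\em Adv. Math.}, 198, 2005.

\bibitem[Tot13]{Tot13}
Burt Totaro.
\newblock On the integral Hodge and Tate conjectures over a number field.
\newblock {\em Forum Math. Sigma}, 1, 2013.

\bibitem[Voi16]{Voi16}
Claire Voisin.
\newblock The Hodge conjecture.
\newblock In {\em Open problems in mathematics}. Springer, 2016.

\bibitem[Wah81]{Wah81}
Jonathan Wahl.
\newblock Smoothings of normal surface singularities.
\newblock {\em Topology}, 20, 1981.

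\end{thebibliography}

\end{document}
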